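\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\sK}{\mathsf K}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Zoom}{\operatorname{Zoom}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Quasiregular smoothing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C65; Secondary 30L05, 57M12}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

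This article determines, in every dimension $n\ge 3$, how smooth a quasiregular mapping can be without being locally injective. We begin with the most basic case of the result.

\begin{theorem}\label{thm:simple}
Let $n\ge 3$ and $1<s<n/(n-2)$. Then there exists a quasiregular map $\bS^n\to\bS^n$ of degree two and of class $C^s$ whose branch set is homeomorphic to $\bS^{n-2}$.
\end{theorem}

A continuous map $f\colon M\to M'$ of oriented Riemannian $n$-manifolds is called \emph{$\sK$-quasiregular} when $f\in W^{1,n}_\loc$ and $\norm{Df}^n\le \sK J_f$ almost everywhere. It is \emph{$\sK$-quasiconformal} if it is also a homeomorphism. The \emph{branch set} of $f$ consists of the points at which $f$ is not a local homeomorphism. For non-integer $s$, class $C^s$ means that the derivatives of order $\lfloor s\rfloor$ exist and are locally H\"older continuous with exponent $s-\lfloor s\rfloor$. All manifolds are connected and have no boundary.

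The range of $s$ in Theorem \ref{thm:simple} is the best possible. By a theorem of Martio, Rickman, and V\"ais\"al\"a \cite{MRV} combined with Sard's theorem, a non-constant quasiregular map of class $C^{n/(n-2)}$ has empty branch set; see \cite[p.~12]{Rickman} and \cite{BH}. V\"ais\"al\"a asked in his 1978 ICM address \cite{Vaisala-ICM} whether $C^1$-smoothness already rules out branching. Bonk and Heinonen \cite{BH} showed that it does not, by proving Theorem \ref{thm:simple} for $n=3$. Kaufman, Tyson, and Wu \cite{KTW} proved it for $n=4$. For $n\ge5$ they obtained examples of class $C^{1+\varepsilon(n)}$ for a small $\varepsilon(n)>0$, using the snowflake embeddings of David and Toro \cite{DT}. As far as we know, the sharpness of the exponent $n/(n-2)$ has remained open in all dimensions $n\ge 5$. Heinonen \cite[Section 7]{Heinonen} identifies the missing ingredient as a quasiconformal map of $\R^n$ which expands a plane of codimension two uniformly and is smooth off this plane.

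\medskip

Theorem \ref{thm:simple} is an instance of a stronger statement, in which the topology of the map is prescribed and the loss of distortion is controlled. The terminology is explained below the statement.

\begin{theorem}[Quasiregular smoothing theorem]\label{thm:smoothing}
Let $n\ge3$ and $1<s<n/(n-2)$. Then there exists a constant $C=C(n,s)\ge 1$ with the following property.

For every piecewise smooth $\sK$-quasiregular map $f\colon M\to M'$ of oriented Riemannian $n$-manifolds, there is a homeomorphism $h\colon M\to M$ for which $f\circ h$ is $C\sK$-quasiregular and of class $C^s$.
\end{theorem}

A map $f$ is \emph{piecewise smooth} if $M$ has a smooth locally finite triangulation such that $f$ is $C^\infty$, with positive Jacobian, on each closed $n$-simplex. Orientation preserving PL branched covers are examples. The manifolds need not be compact, and $C$ depends neither on the triangulation nor on the degree of $f$. It must depend on $s$: for fixed distortion, branching is excluded already at some exponent below $n/(n-2)$ \cite{BH}. Theorem \ref{thm:smoothing} appears to be new also for $n=3$ and $n=4$.

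The homeomorphism $h$ comes from the next theorem, which supplies the expanding maps in all codimensions. We write $d_E=\min\{1,\dist(\cdot,E)\}$.

\begin{theorem}[Snowflake theorem]\label{thm:snowflake}
Let $1\le k<n$ and $k/n<\alpha<1$. Then there exists $\sK=\sK(n,\alpha)\ge1$ with the following property.

Let $E\ne\emptyset$ be a subcomplex, of dimension at most $k$, of a smooth triangulation of a Riemannian $n$-manifold $M$. Then there is a $\sK$-quasiconformal homeomorphism $F\colon M\to M$ which is $C^\infty$ on $M\setminus E$ and satisfies there
\[
\norm{DF}\simeq d_E^{\,\alpha-1}\quad\text{and}\quad \norm{D^lF}\lesssim d_E^{\,\alpha-l}\quad\text{for each } l\ge 2.
\]
The estimates hold in charts, with constants which are uniform on compact subsets of $M$.
\end{theorem}

If $\dim E=k$, the condition $\alpha>k/n$ is forced by the local integrability of $J_F$. In \cite{DT} the exponent $\alpha$ is close to $1$; see also Bishop \cite{Bishop} for a surface in $\R^3$ on which a quasiconformal map expands uniformly.

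\subsection{Applications}

Theorem \ref{thm:smoothing} gives a smooth form of the theorem of Alexander \cite{Alexander} on branched covers of spheres.

\begin{corollary}[Smooth Alexander theorem]\label{cor:Alexander}
Let $n\ge 3$ and $1<s<n/(n-2)$. Then every closed oriented Riemannian $n$-manifold admits a quasiregular map of class $C^s$ onto $\bS^n$.
\end{corollary}

Assouad \cite{Assouad} showed that an interval with the metric $|a-b|^\alpha$ has a bilipschitz embedding into $\R^n$ when $n>1/\alpha$. Products of such curves embed a snowflaked $k$-cube in dimension $k(\lfloor 1/\alpha\rfloor+1)$, and by \cite{DT} dimension $k+1$ suffices for $\alpha$ close to $1$. We obtain the optimal dimension for all $k$ and $\alpha$. The same maps decide which powers of the distance to a plane are quasiconformal Jacobians.

\begin{theorem}[Snowflaked planes]\label{thm:planes}
Let $1\le k<n$.
\begin{enumerate}
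\item For $0<\alpha<1$, the space $(\R^k,|a-b|^\alpha)$ has a bilipschitz embedding into $\R^n$ if and only if $n>k/\alpha$. In that case the embedding may be taken to be the restriction of a quasiconformal map of $\R^n$.
\item The weight $\dist(\cdot,\R^k)^{-t}$ is comparable to the Jacobian of a quasiconformal map of $\R^n$ if and only if $0\le t<n-k$.
\end{enumerate}
\end{theorem}

Balogh, Monti, and Tyson \cite{BMT} proved that a quasiconformal map of $\R^n$ can raise the Hausdorff dimension of $\R^k\times\{y\}$ to $\gamma>k$ only for a set of parameters $y$ of dimension at most $k(n/\gamma-1)$. They asked whether this is sharp. For lines, the answer is yes by Bishop, Hakobyan, and Williams \cite{BHW} in the plane and by Balogh, Tyson, and Wildrick \cite{BTW} in $\R^n$. Our construction gives sharpness for all $k$.

\begin{theorem}[Parallel planes]\label{thm:parallel}
Let $1\le k<\gamma<n$ and $0<\beta<k(n/\gamma-1)$. Then there exist a Cantor set $Y\subset\R^{n-k}$ with $\dim_H Y>\beta$ and a quasiconformal map $F\colon\R^n\to\R^n$ for which $\dim_H F(\R^k\times\{y\})>\gamma$ for every $y\in Y$.
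\end{theorem}

These three results are proved in Part \ref{part:applications}.

\subsection{Outline of the proof}

The scheme resembles the evolution of separating complexes in the Quasiregular cobordism theorem of Pankka and Wu \cite{PW}. There, generations of ever thinner tunnels are laid through a fixed region. The distortion stays bounded because the map belonging to one generation is a scaling on the sets which carry the later generations. Each point is therefore distorted only a bounded number of times. We use this principle, but no theorem from \cite{PW}.

Our generations are the tubes of radius $\rho^j$ around $\R^k$. One step turns a thin tube into a tunnel which winds through a definite fraction of the previous tube. We make one planar fold with $N$ layers for each pair consisting of a tangential and a normal coordinate. This stretches the tube of radius about $N^{-n}$ by the factor $N^{n-k}$ in all directions, which corresponds to the critical exponent $\alpha=k/n$. Folds of this kind are familiar from expanding embeddings of rectangles; see Guth \cite{Guth}.

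In \cite{PW} the sets carrying the later generations are separate cubes, and exact scalings are available. A tube is connected, so by Liouville's theorem it cannot be folded conformally. Folding leaves a bounded error, and these errors would multiply from one generation to the next. We remove the error after each step by corrugations in the manner of Nash \cite{Nash} and Kuiper \cite{Kuiper}. Corrugations of a large fixed amplitude override the metric they start from. Their cost in thickness is independent of $N$, so it does not affect the exponent as $N\to\infty$. Iterated oscillations have been used for snowflake embeddings in \cite{DT} and, in the form of Nash's method, by Tao \cite{Tao}.

This construction is carried out in Part \ref{part:evolution}. In Part \ref{part:localization} we cut it off near the boundary of a simplex and prove the Snowflake theorem by induction on skeleta. In Part \ref{part:smoothing} we round a piecewise smooth map across its $(n-1)$-simplices. We then follow Bonk and Heinonen \cite{BH} and precompose with $F^{-1}$, whose derivative vanishes on $F(E)$.

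\part{Preliminaries}

\section{Deformations of a tube}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\simeq B$ if $A\lesssim B\lesssim A$. Fix $1\le k<n$ and let $m=n-k$. Points of $\R^n$ are written $z=(x,y)\in\R^k\times\R^m$, and $\R^k$ is identified with $\R^k\times\{0\}$. For the variable $y$, the symbol $|y|$ denotes the maximum norm. Let
\[
T(r)=\{(x,y)\colon |y|<r\}\quad\text{and}\quad T=T(1).
\]
We fix a smooth function $\chi\colon\R^m\to[0,1]$ which has compact support in $\{|y|<1\}$ and equals $1$ on $\{|y|\le 1/2\}$.

\begin{definition}
A \emph{deformation} is the time-one map of a vector field $X_t$ on $\R^n$, $t\in[0,1]$, which is smooth in $z$, piecewise smooth in $t$, vanishes outside $T$, and satisfies $\sup_{t,z}\norm{D^lX_t(z)}\le B_l<\infty$ for each $l\ge0$. A family of deformations is \emph{uniform} if the same numbers $B_l$ can be used for all its members.
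\end{definition}

A deformation is a diffeomorphism of $\R^n$ which preserves $T$ and is the identity outside $T$. In a uniform family, the derivatives of each positive order of the maps and of their inverses have a common bound. Compositions of a fixed number of members of uniform families form a uniform family. For $0<r\le1$ we denote
\[
h^{[r]}(z)=r\,h(z/r).
\]
This is a deformation which is the identity outside $T(r)$. For fixed $r$, the operation $h\mapsto h^{[r]}$ preserves uniformity.

We record the distortion accumulated on a tube as a Riemannian metric.

\begin{definition}
A smooth field $g$ of symmetric $n\times n$ matrices on $T$ is an \emph{$L$-controlled metric} if $L^{-1}I\le g\le LI$ and $\norm{Dg}\le L$.
\end{definition}

Let $h^*g=(Dh)^{\mathsf T}(g\circ h)Dh$. If $g$ is $L$-controlled and $h$ belongs to a uniform family, then $h^*g$ is $L'$-controlled, where $L'$ depends only on $L$ and the family. For $\Theta>0$ and $0<\rho\le1$, we define a metric on $T$ by
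\[
\Zoom(g,h,\Theta,\rho)(z)=\Theta^{-2}(h^*g)(\rho z).
\]
It compares $h$ on the tube $T(\rho)$ with a scaling by $\Theta$. The chain rule gives
\begin{equation}\label{eq:zoom}
\Zoom\bigl(\Zoom(g,h_1,\Theta_1,\rho_1),h_2,\Theta_2,\rho_2\bigr)
=\Zoom\bigl(g,h_1\circ h_2^{[\rho_1]},\Theta_1\Theta_2,\rho_1\rho_2\bigr).
\end{equation}

\section{Types of maps}

The following notion keeps track of higher derivatives.

\begin{definition}
Let $r$ and $R$ be positive functions. A smooth local diffeomorphism $G$ has \emph{type $(r,R)$} on a set if there are constants $C_0,C_1,\ldots$ for which, on this set,
\[
\norm{(DG)^{-1}}\le C_0\, r/R\quad\text{and}\quad \norm{D^lG}\le C_l\,R\,r^{-l}\quad\text{for } l\ge1 .
\]
\end{definition}

For example, the maps $h^{[r]}$, with $h$ in a uniform family, have type $(r,r)$ with constants independent of $h$ and $r$.

\begin{lemma}\label{lemma:type}
Let $G$ have type $(r,R)$.
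\begin{enumerate}
\item If $G'$ has type $(r',R')$ and $R\lesssim r'\circ G$, then $G'\circ G$ has type $\bigl(r,\,R\cdot (R'/r')\circ G\bigr)$.
\item If $G$ is injective, then $G^{-1}$ has type $(R\circ G^{-1},r\circ G^{-1})$.
\end{enumerate}
The new constants depend only on $n$ and the given ones.
\end{lemma}

\begin{proof}
By the chain rule, $\norm{D^l(G'\circ G)}\lesssim\sum_{i=1}^l R'(R/r')^i r^{-l}\lesssim R'(R/r')r^{-l}$, where $r'$ and $R'$ are evaluated at the image point. The bound for the inverse of the derivative is immediate. For the second claim, fix a point $z$ and rescale the domain by $r(z)$ and the target by $R(z)$. The derivatives of the rescaled map at this point, and the inverse of its first derivative, are then bounded by constants. Hence so are the derivatives of its inverse.
\end{proof}

On a manifold, we use types for continuous maps which are smooth off a closed set $E$, and for locally bounded $r$ and $R$. The estimates are then required in charts, uniformly near each point of the manifold, including the points of $E$. By Lemma \ref{lemma:type}, this does not depend on the charts.

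We also use the following standard facts; see \cite{Vaisala-book,Rickman}. Quasiconformal maps preserve sets of measure zero, and distortion constants multiply under composition. A sequence of $\sK$-quasiconformal homeomorphisms of $\R^n$ which is eventually constant near each point of a dense open set converges locally uniformly to a $\sK$-quasiconformal homeomorphism. Finally, a quasiconformal map $F$ of $\R^n$ is quasisymmetric. In particular,
\begin{equation}\label{eq:qs}
|F(a)-F(b)|^n\simeq\int_B J_F
\end{equation}
whenever $B$ is a ball of radius comparable to $|a-b|$ with $\dist(a,B)\lesssim|a-b|$.

\part{Evolution}\label{part:evolution}

\section{Statement of the Evolution theorem}

The goal of this part is the following theorem.

\begin{theorem}[Evolution of tubes]\label{thm:evolution}
Let $k/n<\alpha<1$. Then there exist $\rho\in(0,1/32]$, $\sK\ge1$, and a uniform sequence $(h_j)_{j\ge0}$ of deformations for which the maps
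\[
H_j=h_j^{[\rho^j]},\qquad F_{i,j}=H_i\circ\cdots\circ H_{j-1},\qquad F_{i,i}=\id,
\]
have the following properties for all $0\le i\le j$:
\begin{enumerate}
\item $F_{i,j}$ has type $(\rho^j,\rho^{\alpha j+(1-\alpha)i})$ on $T(\rho^j)$, with constants independent of $i$ and $j$, and
\item $F_{i,j}\colon\R^n\to\R^n$ is $\sK$-quasiconformal.
\end{enumerate}
\end{theorem}

The proof rests on two propositions. The first gives the optimal expansion, at the price of a bounded loss of control.

\begin{proposition}[Folding]\label{prop:folding}
There exist $L=L(n)\ge1$ and $c=c(n,k)\in(0,1)$ with the following property. For every sufficiently large integer $N$, there is a deformation $h$ for which $\Zoom(g,h,N^m,cN^{-n})$ is $L$-controlled whenever $g$ is $4$-controlled.
\end{proposition}

The second restores the control.

\begin{proposition}[Resetting]\label{prop:resetting}
For every $L\ge1$ there exist $\lambda\ge1$, $\rho_0\in(0,1)$, and a uniform family $\cH$ with the following property. For every $L$-controlled metric $g$, there is $h\in\cH$ for which $\Zoom(g,h,\lambda,\rho)$ is $4$-controlled for all $0<\rho\le\rho_0$.
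\end{proposition}

\section{Folding}

We first fold a strip in the plane.

\begin{lemma}\label{lemma:planar}
There is an absolute constant $A\ge2$ such that, for every sufficiently large integer $N$, there exist
\begin{enumerate}
\item a smooth embedding $\psi_N\colon\R\times[-1,1]\to\R\times(-AN,AN)$ for which $\norm{D\psi_N}$, $\norm{(D\psi_N)^{-1}}$, and $\norm{D^2\psi_N}$ are at most $A$, and
\item a smooth time-dependent vector field on $\R^2$, periodic in the first coordinate and supported in $\R\times(-AN,AN)$, whose time-one map $G_N$ satisfies $G_N(t/N,u)=\psi_N(t,u)$ for $|u|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth convex arc in the shape of a U, which begins and ends with vertical segments and has its end points at the same height. Let $a$ be its width and $b$ its length. For $N>b/a$, join translates of this arc and of its reflection in a horizontal line, alternately, by vertical segments of length $aN-b$ centered on the horizontal axis. We obtain a smooth embedded curve $c_N$ of unit speed with
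\[
c_N(t+2aN)=c_N(t)+(2a,0).
\]
Its derivatives have bounds independent of $N$, and it stays within distance $aN$ of the horizontal axis. Identify $\R^2$ with $\mathbb C$ and set
\[
\psi_N(t,u)=c_N(t)+iu\,c_N'(t).
\]
If the original arc is first enlarged by a sufficiently large fixed factor, then $\psi_N$ is an orientation preserving embedding for $|u|\le1$, and (1) holds.

The map $(t,u)\mapsto\psi_N(Nt,u)$ commutes with translation by $(2a,0)$. It descends to an orientation preserving embedding of the annulus $(\R/2a\Z)\times[-1,1]$ into $(\R/2a\Z)\times(-AN,AN)$, and this embedding is homotopic to the inclusion. Homotopic essential simple closed curves on a surface are isotopic \cite[Section 1.2]{FM}. By the uniqueness of tubular neighborhoods and the isotopy extension theorem \cite{Hirsch}, a compactly supported isotopy of the open annulus therefore carries the inclusion to our embedding. Lift its generating vector field to the strip and extend it by zero. The time-one map is as in (2) up to a deck translation, which we absorb by shifting the parameter of $c_N$ by a multiple of $2aN$.
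\end{proof}

We do not claim that the vector field in (2) has bounds independent of $N$. Only the bounds in (1) need to be uniform.

\begin{proof}[Proof of Proposition \ref{prop:folding}]
Let $r_i=\frac12(AN)^{-i}$ for $i=0,\ldots,k$. For $1\le i\le k$ and $1\le l\le m$, let $\Psi_{il}$ be the map, defined for $|y_l|\le r_i$, which acts by
\[
(x_i,y_l)\mapsto r_i\,\psi_N(x_i/r_i,\,y_l/r_i)
\]
and fixes the other coordinates. In its image $|y_l|<r_{i-1}$. Hence $\Psi_i=\Psi_{im}\circ\cdots\circ\Psi_{i1}$ maps $T(r_i)$ into $T(r_{i-1})$, and
\[
\Psi=\Psi_1\circ\cdots\circ\Psi_k\colon T(r_k)\to T(1/2)
\]
is well defined. It is a composition of $km$ maps, so
\begin{equation}\label{eq:Psi}
\norm{D\Psi}+\norm{(D\Psi)^{-1}}+r_k\norm{D^2\Psi}\le C(n).
\end{equation}

We now realize $\Psi$ by a deformation. Rescale the vector field of Lemma \ref{lemma:planar} by $r_i$, let it act in the coordinates $(x_i,y_l)$, and multiply it by $\chi(y)$. The resulting deformation $G_{il}$ satisfies $\Psi_{il}=G_{il}\circ S_i$ on $T(1/2)\cap\{|y_l|\le r_i\}$, where $S_i$ divides $x_i$ by $N$. Conjugates of deformations by $S_i$ are deformations. Moving all the factors $S_i$ to the right, we find a deformation $G$ with
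\[
\Psi(x,y)=G(N^{-m}x,y)\quad\text{on } T(r_k).
\]
Let $\rho=r_kN^{-m}=cN^{-n}$, where $c=\frac12A^{-k}$. The time-one map $G'$ of the field $m(\log N)\chi(y)(0,y)$ equals $(x,N^my)$ on $T(\rho)$. Thus the deformation $h=G\circ G'$ satisfies $h(z)=\Psi(N^mz)$ on $T(\rho)$, and
\[
\Zoom(g,h,N^m,\rho)(z)=(\Psi^*g)(r_kz).
\]
By \eqref{eq:Psi}, this metric is $L(n)$-controlled if $g$ is $4$-controlled.
\end{proof}

\section{Resetting}

Along the core $\R^k$, a corrugation changes one diagonal entry of the tangential part of a metric and almost preserves the other tangential entries. The next lemma is an ambient version of Kuiper's construction \cite{Kuiper}. Since only bounded accuracy is needed in the diagonal entry, we can use explicit profiles.

\begin{lemma}[Corrugation]\label{lemma:corrugation}
Let $L,\lambda\ge1$, $\varepsilon>0$, and $1\le i\le k$. Then there is a uniform family $\cH$ with the following property. If $g$ is $L$-controlled and $g_{ii}\le\lambda^2/100$ on $\R^k$, then there exists $h\in\cH$ for which, on $\R^k$,
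\[
\tfrac12\lambda^2\le(h^*g)_{ii}\le\tfrac52\lambda^2
\]
and $|(h^*g)_{ab}-g_{ab}|\le\varepsilon$ for all $a,b\le k$ with $(a,b)\ne(i,i)$.
\end{lemma}

\begin{proof}
We use two small parameters $\eta$ and $\mu$. They are chosen in this order and depend only on $n,L,\lambda$, and $\varepsilon$.

\medskip
\noindent\emph{Step 1: Profiles.} For $0<\tau\le1$ let $\Delta=\cos^2t+\tau^2\sin^2t$ and
\[
p(\tau,t)=\frac{\tau}{\Delta},\qquad q(\tau,t)=\frac{\cos t}{\sqrt\Delta}.
\]
Then $p\ge\tau$, and the averages of $p$ and $q$ over $t\in[0,2\pi]$ are $1$ and $0$. With $u=\tau^2/\Delta\in(0,1]$ we have $\tau^2p^2+q^2=u^2+1-u\sin^2t$. Hence
\begin{equation}\label{eq:profiles}
\tfrac34\le\tau^2p^2+q^2\le2 .
\end{equation}

\medskip
\noindent\emph{Step 2: Directions.} Let $\bar g$ be the mollification of $x\mapsto g(x,0)$ at scale $\eta$. Then $L^{-1}I\le\bar g\le LI$, $\bar g_{ii}\le\lambda^2/100$, and $\norm{\bar g-g(\cdot,0)}\le L\eta$. The derivatives of $\bar g$ of each order are bounded in terms of $n$, $L$, and $\eta$. In this step, lengths and orthogonality refer to $\bar g(x)$.

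Let $P=\ker dx_i\subset\R^n$, and let $P'\subset P$ be the span of the vectors $e_a$ with $a\le k$ and $a\ne i$. Write
\[
e_i=v(x)+w(x),\qquad v\perp P,\quad w\in P.
\]
Then $dx_i(v)=1$, $L^{-1/2}\le|v|\le\lambda/10$, and $|w|\le\lambda/10$. Let $\nu(x)\in P$ be the component of $e_n$ orthogonal to $P'$, normalized to unit length. Thus $v$, $\nu$, and $P'$ are mutually orthogonal. Set $\tau(x)=|v(x)|/\lambda$ and
\[
V(x,t)=\int_0^t\Bigl(\bigl(p(\tau(x),t')-1\bigr)v(x)+\lambda\, q(\tau(x),t')\,\nu(x)\Bigr)\,dt' .
\]
The function $V$ is $2\pi$-periodic in $t$, and all its derivatives have bounds independent of $g$. The bound for $\partial_tV$ is also independent of $\eta$. We have $\partial_tV\perp P'$ and
\[
e_i+\partial_tV=w+(pv+\lambda q\nu).
\]
By \eqref{eq:profiles}, the vector in parentheses has length between $\sqrt3\lambda/2$ and $\sqrt2\lambda$. Therefore
\begin{equation}\label{eq:length}
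0.58\,\lambda^2\le|e_i+\partial_tV|^2\le2.3\,\lambda^2 .
\end{equation}

\medskip
\noindent\emph{Step 3: The deformation.} For $\theta\in[0,1]$, let
\[
h_\theta(x,y)=(x,y)+\theta\mu\,\chi(y)\,V(x,x_i/\mu).
\]
Then
\[
Dh_\theta=I+\theta\chi\,\partial_tV\otimes dx_i+O(\mu),
\]
where the error term depends on $\eta$ but not on $g$. Consequently
\[
\det Dh_\theta=1+\theta\chi(p-1)+O(\mu)\ge \tfrac12L^{-1/2}\lambda^{-1}
\]
for small $\mu$. So $h_\theta$ is a proper local diffeomorphism of $\R^n$, hence a diffeomorphism, and it is the identity outside $T$. The vector field $(\partial_\theta h_\theta)\circ h_\theta^{-1}$ has bounds of all orders which are independent of $g$. The maps $h=h_1$ thus form a uniform family.

On $\R^k$ we have $Dh\,e_i=e_i+\partial_tV+O(\mu)$, and $Dh\,e_a=e_a+O(\mu)$ for the other indices $a\le k$. Also $g\circ h=\bar g+O(\eta)+O(\mu)$. The claim follows from \eqref{eq:length} and from $\partial_tV\perp P'$, once $\eta$ and then $\mu$ are small enough.
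\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:resetting}]
Let $\lambda^2=100\,n(L+1)$.

\medskip
\noindent\emph{Step 1: Tangential directions.} Apply Lemma \ref{lemma:corrugation} with this $\lambda$ and with $\varepsilon=1/k$ for $i=1,\ldots,k$ in turn, each time to the metric produced by the previous application. The control constants grow, but they depend only on $n$ and $L$. Before the $i$th application, the entry $(i,i)$ is at most $L+1\le\lambda^2/100$ on $\R^k$, so the lemma applies.

We obtain a deformation $h'$, belonging to a uniform family, for which $g'=(h')^*g$ is $L'(n,L)$-controlled. On $\R^k$, the upper left $k\times k$ block $\Gamma$ of $g'$ has diagonal entries in $[\frac12\lambda^2-1,\frac52\lambda^2+1]$. Its other entries have absolute value at most $L+1$. Hence
\begin{equation}\label{eq:block}
0.49\,\lambda^2I\le \Gamma\le2.51\,\lambda^2I .
\end{equation}

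\medskip
\noindent\emph{Step 2: Normal directions.} Let $\bar g$ be the mollification of $g'(\cdot,0)$ at a small scale $\eta$. Its upper left block $\bar\Gamma$ also satisfies \eqref{eq:block}. Let $\nu_1(x),\ldots,\nu_n(x)$ be the $\bar g(x)$-orthonormal basis obtained from $e_1,\ldots,e_n$ by the Gram--Schmidt process. Let $W(x)$ be the matrix with columns $e_1,\ldots,e_k,\lambda\nu_{k+1},\ldots,\lambda\nu_n$. Then
\[
W^{\mathsf T}\bar g\,W=\bar\Gamma\oplus\lambda^2I .
\]
The matrix $W$ is upper triangular. Its entries are bounded, and its diagonal entries have a positive lower bound, in terms of $L'$ and $\lambda$ only. The matrices $W_t=I+t(W-I)$, $t\in[0,1]$, are therefore uniformly invertible.

The matrix $(W-I)W_t^{-1}$ annihilates $\R^k$. Hence the vector field
\[
X_t(x,y)=\chi(y)\,(W(x)-I)\,W_t(x)^{-1}(0,y)
\]
vanishes on $\R^k$ and has derivative $(\partial_tW_t)W_t^{-1}$ there. Its time-one map $h''$ belongs to a uniform family, fixes $\R^k$ pointwise, and satisfies $Dh''=W$ on $\R^k$.

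Let $h=h'\circ h''$. If $\eta=\eta(n,L)$ is small, then $\frac13\lambda^2I\le h^*g\le3\lambda^2I$ on $\R^k$. Moreover, $h^*g$ is $L''(n,L)$-controlled on $T$. Thus $\Zoom(g,h,\lambda,\rho)$ lies between $\frac13I$ and $3I$ on $\R^k$, and its derivative is at most $\rho L''$. It is $4$-controlled for all $\rho\le\rho_0(n,L)$.
\end{proof}

\section{Proof of the Evolution theorem}

Folding followed by resetting is a step which can be repeated indefinitely.

\begin{proposition}[Evolution step]\label{prop:step}
Let $k/n<\alpha<1$. Then there are arbitrarily small numbers $\rho>0$ for which there exists a uniform family $\cH$ with the following property. For every $4$-controlled metric $g$, there is $h\in\cH$ for which $\Zoom(g,h,\rho^{\alpha-1},\rho)$ is $4$-controlled.
\end{proposition}

\begin{proof}
Let $L$ and $c$ be given by Proposition \ref{prop:folding}. Let $\lambda$ and $\rho_0$ be given by Proposition \ref{prop:resetting} for this $L$. None of these numbers depends on $N$. Define $\rho$ by
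\[
\rho^{\alpha-1}=\lambda N^m .
\]
The condition $\alpha>k/n$ is equivalent to $m/(1-\alpha)>n$. Hence $\rho\le\rho_0\,cN^{-n}$ for all large $N$. Fix such an $N$. We apply Proposition \ref{prop:folding}, and then Proposition \ref{prop:resetting} with the radius $\rho/(cN^{-n})$. The claim follows from \eqref{eq:zoom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:evolution}]
Take $\rho$ and $\cH$ from Proposition \ref{prop:step} with $\rho^\alpha\le1/32$, and let $\Theta=\rho^{\alpha-1}$. Starting from $g_0=I$, choose $h_j\in\cH$ for which $g_{j+1}=\Zoom(g_j,h_j,\Theta,\rho)$ is $4$-controlled. By \eqref{eq:zoom}, $g_j=\Zoom(I,F_{0,j},\Theta^j,\rho^j)$. So the singular values of $DF_{0,j}$ on $T(\rho^j)$ lie in $[\Theta^j/2,2\Theta^j]$. Since $F_{0,j}=F_{0,i}\circ F_{i,j}$ and $F_{i,j}$ preserves $T(\rho^i)$, it follows that
\begin{equation}\label{eq:scaling}
\tfrac14\Theta^{j-i}|\xi|\le|DF_{i,j}(z)\xi|\le4\Theta^{j-i}|\xi|\quad\text{for } z\in T(\rho^j),\ \xi\in\R^n .
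\end{equation}

We prove (2) first. The map $F_{i,j}$ is the identity outside $T(\rho^i)$, and \eqref{eq:scaling} bounds its distortion on $T(\rho^j)$. For $i\le l<j$,
\begin{equation}\label{eq:shell}
F_{i,j}=F_{i,l}\circ H_l\quad\text{on } T(\rho^l)\setminus T(\rho^{l+1}).
\end{equation}
Here $H_l$ preserves $T(\rho^l)$, and its distortion is bounded in terms of $\cH$. The distortion of $F_{i,l}$ on $T(\rho^l)$ is bounded by \eqref{eq:scaling}. This proves (2).

For (1), fix $i$ and define on $T$ the maps
\[
P_j(z)=\rho^{-\alpha j-(1-\alpha)i}F_{i,j}(\rho^jz)\quad\text{and}\quad u_j(z)=h_j(\rho z).
\]
Then $P_i=\id$ and $P_{j+1}=\rho^{-\alpha}P_j\circ u_j$. By \eqref{eq:scaling}, $DP_j$ and its inverse have norm at most $4$. Applied to $F_{j,j+1}=H_j$, the same estimate gives $\norm{Du_j}\le4\rho^\alpha$. The higher derivatives of $u_j$ are bounded in terms of $\cH$.

Let $l\ge2$, and suppose that the derivatives of $P_j$ of orders $1,\ldots,l-1$ are bounded independently of $i$ and $j$. The chain rule gives
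\[
\sup_T\norm{D^lP_{j+1}}\le\rho^{-\alpha}(4\rho^\alpha)^l\sup_T\norm{D^lP_j}+C_l\le\tfrac12\sup_T\norm{D^lP_j}+C_l .
\]
Hence $\norm{D^lP_j}\le2C_l$ for all $j$. Induction on $l$ proves (1).
\end{proof}

\part{Localization}\label{part:localization}

\section{Evolution in a horn}

Let $\Omega\subset\R^k$ be a bounded open set and $\delta(x)=\dist(x,\R^k\setminus\Omega)$. For $a\ge1$, we call
\[
U(\Omega,a)=\{(x,y)\colon |y|<\delta(x)/a\}
\]
a \emph{horn over $\Omega$}. In this section we confine the evolution to a horn. The distortion will not depend on how thin the horn is.

\begin{proposition}\label{prop:horn}
Let $k/n<\alpha<1$. There exists $\sK=\sK(n,\alpha)$ such that, for every $\Omega$ and every sufficiently large $a$, there is a $\sK$-quasiconformal homeomorphism $F$ of $\R^n$ with the following properties:
\begin{enumerate}
\item $F$ is the identity outside $U(\Omega,a)$, and $|F(z)-z|\le\delta(x)/2$ for all $z=(x,y)$,
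\item $F$ is a smooth local diffeomorphism off $\overline\Omega$, and
\item $F$ has type $(|y|,\,|y|^\alpha\delta(x)^{1-\alpha})$ on $U(\Omega,a)\setminus\R^k$.
\end{enumerate}
The constants in (3) may depend on $a$.
\end{proposition}

\begin{proof}
We use the notation of Theorem \ref{thm:evolution}. Let $X_{j,t}$ be vector fields with common bounds which generate the maps $h_j$, and let $B$ be an upper bound for $|X_{j,t}|$. Let $a\ge\max\{1,\,2B/\rho,\,\sup\delta\}$.

Mollifying the characteristic function of $\{\delta\ge\frac32a\rho^j\}$ at scale $\rho^j/4$, we obtain smooth functions $\eta_j\colon\R^k\to[0,1]$ for which
\[
\eta_j=0\ \text{ on }\{\delta\le a\rho^j\},\qquad \eta_j=1\ \text{ on }\{\delta\ge2a\rho^j\},\qquad \norm{D^l\eta_j}\le C(n,l)\rho^{-jl}.
\]
Let $\widetilde H_j$ be the time-one map of the field $\eta_j(x)\rho^jX_{j,t}(z/\rho^j)$. Its trajectories have length at most $B\rho^j$, and it is the identity outside $T(\rho^j)\cap U(\Omega,a)$. Moreover, $\widetilde H_j=\tilde h_j^{[\rho^j]}$, where $\tilde h_j$ belongs to a uniform family which is independent of $\Omega$ and $a$. Set
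\[
\widetilde F_j=\widetilde H_0\circ\cdots\circ\widetilde H_{j-1}.
\]
This map is the identity near every point with $\delta(x)=0$.

Now fix $z=(x,y)$ with $\delta(x)>0$, and let $i\ge1$ be the integer for which
\[
3a\rho^i<\delta(x)\le3a\rho^{i-1}.
\]
The flows of the generations $j\ge i$ together move a point by at most $2B\rho^i<a\rho^i$. Points near $z$ therefore stay in $\{\delta>2a\rho^i\}$ under these flows, and there $\eta_j=1$ for all $j\ge i$. If generation $i-1$ is included, the total displacement is at most $2B\rho^{i-1}\le a\rho^i<\delta(x)/3$. Points near $z$ then end in $\{\delta<a\rho^{i-2}\}$, where all earlier generations act as the identity. Hence, near $z$, we have $\widetilde F_j=\id$ for $j<i$ and
\begin{equation}\label{eq:local}
\widetilde F_j=\widetilde H_{i-1}\circ F_{i,j}\quad\text{for } j\ge i .
\end{equation}

By \eqref{eq:local} and Theorem \ref{thm:evolution}, the diffeomorphisms $\widetilde F_j$ are $\sK(n,\alpha)$-quasiconformal. The sequence is eventually constant near each point outside $\overline\Omega$. It thus converges to a $\sK$-quasiconformal homeomorphism $F$, which satisfies (1) and (2).

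To prove (3), let $z\in U(\Omega,a)\setminus\R^k$ and note that $\rho^i\simeq\delta(x)$. The map $\widetilde H_{i-1}$ has type $(\rho^i,\rho^i)$. If $|y|>\rho^i$, then $|y|\simeq\delta(x)$ and $F=\widetilde H_{i-1}$ near $z$, so the claim holds. Otherwise $\rho^{l+1}<|y|\le\rho^l$ for some $l\ge i$, and
\[
F=\widetilde H_{i-1}\circ F_{i,l}\circ H_l
\]
near $z$. By Theorem \ref{thm:evolution} and Lemma \ref{lemma:type}, this map has type $(\rho^l,\rho^{\alpha l+(1-\alpha)i})$ on the closure of $T(\rho^l)$. This is the required estimate at $z$.
\end{proof}

\section{Proof of the Snowflake theorem}\label{sec:snowflake}

We first place horns over the simplices of a smooth triangulation of $M$. Each simplex is a flat simplex in some chart. After a locally finite subdivision and linear changes of coordinates, we may assume that each $l$-simplex $\sigma$ has a neighborhood with a $2$-bilipschitz chart in which $\sigma\subset\R^l$. For $1\le l<n$, let $U_\sigma$ be a horn over the interior of $\sigma$ in this chart, and let $\delta(x)=\dist(x,\partial\sigma)$. For a vertex $\sigma$, let $U_\sigma$ be a small ball centered at $\sigma=0$, write $y$ for the whole coordinate, and let $\delta=1$.

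Let $E^{(l)}$ be the $l$-skeleton of a subcomplex $E$, and denote $d_l=d_{E^{(l)}}$ and $d_{-1}=1$. A smooth triangulation is locally bilipschitz equivalent to a Euclidean complex. Hence $\dist(x,\tau)\gtrsim\delta(x)$ for $x\in\sigma$ whenever $\sigma$ is not a face of the simplex $\tau$. If the horns are sufficiently thin, then for each $l$ we have the following, with locally uniform constants.
\begin{itemize}
\item[(a)] The horns over the $l$-simplices are mutually disjoint, and each lies in the open star of its simplex.
\item[(b)] In the horn over an $l$-simplex of $E$, we have $d_l\simeq|y|$ and $d_{l-1}\simeq\delta(x)$.
\item[(c)] Outside the horns over the $l$-simplices of $E$, we have $d_l\simeq d_{l-1}$.
\end{itemize}
Property (c) holds because a point whose distance to an $l$-simplex $\sigma$ is a sufficiently small multiple of its distance to $E^{(l-1)}$ lies in $U_\sigma$.

\begin{proof}[Proof of Theorem \ref{thm:snowflake}]
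For $l=0,\ldots,k$ we define a homeomorphism $G_l\colon M\to M$, which is the identity outside the horns over the $l$-simplices of $E$. In the ball around a vertex, $G_0$ is a rescaled copy of a fixed radial homeomorphism of the unit ball. We choose this radial map to be a diffeomorphism off the origin and the identity near the boundary, and to send the radius $r$ to $r^\alpha$ near the origin. For $l\ge1$ we have $\alpha>l/n$, and we take $G_l$ in each horn to be the map of Proposition \ref{prop:horn}, with $l$ in place of $k$.

By (a) and the choice of charts, $G_l$ is $\sK(n,\alpha)$-quasiconformal. It is smooth off $E^{(l)}$ and fixes $E^{(l-1)}$ pointwise. By (b) and (c), it has type $(d_l,\,d_l^\alpha d_{l-1}^{1-\alpha})$ on $M\setminus E^{(l)}$. It preserves each horn and changes $\delta$ at most by a factor $2$, so
\[
d_{l-1}\circ G_l\simeq d_{l-1}.
\]

We claim that $G_0\circ\cdots\circ G_l$ has type $(d_l,d_l^\alpha)$ on $M\setminus E^{(l)}$. This holds for $l=0$. Suppose it holds for $l-1$. Since
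\[
d_l^\alpha d_{l-1}^{1-\alpha}\le d_{l-1}\simeq d_{l-1}\circ G_l,
\]
Lemma \ref{lemma:type} applies. It shows that $G_0\circ\cdots\circ G_l$ has type
\[
\bigl(d_l,\ d_l^\alpha d_{l-1}^{1-\alpha}\cdot d_{l-1}^{\alpha-1}\bigr)=(d_l,d_l^\alpha).
\]
Thus $F=G_0\circ\cdots\circ G_k$ has type $(d_E,d_E^\alpha)$, which gives the asserted estimates. It has at most $n$ factors, so its distortion depends only on $n$ and $\alpha$.
\end{proof}

\part{Smoothing}\label{part:smoothing}

\section{Rounding of creases}

The Snowflake theorem is to be applied to a skeleton of codimension two. For this reason we first remove the singularities of $f$ in codimension one.

\begin{proposition}\label{prop:creases}
Let $f\colon M\to M'$ be a piecewise smooth $\sK$-quasiregular map. Then there exist a smooth triangulation of $M$, with $(n-2)$-skeleton $E$, and a homeomorphism $\phi\colon M\to M$ for which $f\circ\phi$ is $2\sK$-quasiregular, smooth on $M\setminus E$, and of type $(d_E,d_E)$.
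\end{proposition}

\begin{proof}
Subdivide the triangulation associated with $f$ so that we have the charts of Section \ref{sec:snowflake} and the image of each simplex lies in a chart of $M'$.

\medskip
\noindent\emph{Step 1: Rounding.} Let $\sigma\subset\R^{n-1}$ be an $(n-1)$-simplex; the coordinate $y$ is now real. Let $r$ be a regularized distance to $\partial\sigma$, that is, a smooth function on the interior of $\sigma$ with $r\simeq\delta$ and $\norm{D^lr}\lesssim\delta^{1-l}$; see \cite[Chapter VI]{Stein}. For small $\varepsilon=\varepsilon_\sigma>0$, the sets
\[
V_\sigma=\{(x,y)\colon|y|<\varepsilon r(x)\}
\]
are mutually disjoint. The halves $\pm y>0$ of $V_\sigma$ lie in the two $n$-simplices containing $\sigma$. Let $f_\pm$ be smooth extensions, to a neighborhood of $\sigma$, of the restrictions of $f$ to these simplices, and let
\[
q(x,y)=\int_0^1\partial_y(f_+-f_-)(x,ty)\,dt .
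\]
Then $f=f_-+\max\{y,0\}\,q$ in $V_\sigma$. Fix a smooth function $\psi\colon\R\to\R$ with $0\le\psi'\le1$ and $\psi(t)=\max\{t,0\}$ for $|t|\ge1/2$. Define
\[
\tilde f=f_-+\varepsilon r\,\psi\Bigl(\frac{y}{\varepsilon r}\Bigr)\,q\quad\text{in } V_\sigma ,
\]
and $\tilde f=f$ outside the sets $V_\sigma$. The map $\tilde f$ is continuous, it is smooth on $M\setminus E$, and locally $\norm{D^l\tilde f}\lesssim d_E^{\,1-l}$. In $V_\sigma$ we have $|\tilde f-f|\lesssim\varepsilon r$ and
\[
D\tilde f(x,y)=(1-\psi')\,Df_-(x,0)+\psi'\,Df_+(x,0)+O(\varepsilon),
\]
with constants independent of $\varepsilon$.

The linear maps $Df_\pm(x,0)$ differ by a map of rank at most one. On the segment joining them, the determinant is therefore affine, and the function $\Lambda\mapsto\norm{\Lambda}^n-\sK\det\Lambda$ is convex. Here the norm and the determinant refer to the Riemannian metrics at $(x,0)$ and $f(x,0)$. So every $\Lambda$ on the segment satisfies $\norm\Lambda^n\le\sK\det\Lambda$, and $\det\Lambda$ has a positive lower bound for $x\in\sigma$. For small $\varepsilon$, the map $\tilde f$ thus has type $(d_E,d_E)$. It is locally Lipschitz and $2\sK$-quasiregular.

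\medskip
\noindent\emph{Step 2: The homeomorphism.} Let $B_x$ be the ball with center $(x,0)$ and radius $c\,r(x)$, where $c>0$ is small and independent of $\varepsilon$. On $B_x$, the derivative $Df$ takes values in a small convex neighborhood of the segment above, and this neighborhood consists of uniformly invertible matrices. Integration along line segments shows that $f|_{B_x}$ is bilipschitz, with a constant independent of $x$. By invariance of domain, $f(B_x)$ contains a ball about $f(x,0)$ of radius comparable to $r(x)$.

For small $\varepsilon$ and $z=(x,y)\in V_\sigma$, there is hence a unique point $\phi(z)\in B_x$ with $f(\phi(z))=\tilde f(z)$. It satisfies $|\phi(z)-z|\lesssim\varepsilon r(x)$. Extend $\phi$ by the identity outside the sets $V_\sigma$. Then $\phi$ is a proper continuous map, $\phi^{-1}(E)=E$, and $\phi$ is a local homeomorphism on $M\setminus E$. Thus $\phi$ restricts to a covering map of the connected set $M\setminus E$ onto itself. For small $\varepsilon$, the barycenter of an $n$-simplex has exactly one preimage. So $\phi$ is a homeomorphism, and $\tilde f=f\circ\phi$.
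\end{proof}

\section{Proof of the Quasiregular smoothing theorem}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
After increasing $s$ slightly, we may assume that $s$ is not an integer. Let $\alpha=1/s$, so that $(n-2)/n<\alpha<1$. Take $E$ and $\phi$ from Proposition \ref{prop:creases}, and let $F$ be the map of Theorem \ref{thm:snowflake} for $E$ and $\alpha$. Set
\[
h=\phi\circ F^{-1},\qquad G=f\circ h,\qquad \Sigma=F(E).
\]
Then $G$ is $C(n,s)\sK$-quasiregular and $\Sigma$ has measure zero. It remains to check that $G$ is of class $C^s$. All estimates below are local.

We first observe that
\begin{equation}\label{eq:distance}
d_\Sigma\circ F\simeq d_E^{\,\alpha}.
\end{equation}
Indeed, let $z$ be near $E$ and $d=d_E(z)$. The image of a shortest path from $z$ to $E$ has length at most $C\int_0^dt^{\alpha-1}\,dt\simeq d^\alpha$. Conversely, the preimage of a path from $F(z)$ to $\Sigma$ must leave the ball $B(z,d/2)$. In this ball $F$ multiplies lengths by a factor comparable to $d^{\alpha-1}$.

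By \eqref{eq:distance} and Lemma \ref{lemma:type}, the map $F^{-1}$ has type $(d_\Sigma,d_\Sigma^{\,s})$. Since $f\circ\phi$ has type $(d_E,d_E)$, the same lemma gives
\begin{equation}\label{eq:final}
\norm{D^lG}\lesssim d_\Sigma^{\,s-l}\quad\text{on } M\setminus\Sigma,\text{ for each } l\ge1 .
\end{equation}

Let $j=\lfloor s\rfloor$. For $1\le l\le j$, extend $D^lG$ by zero over $\Sigma$. By \eqref{eq:final} these extensions are continuous. Since $G\in W^{1,n}_\loc$ and $\Sigma$ is a null set, the weak derivative of $G$ is continuous, and so $G$ is of class $C^1$. For $l<j$ we have $D^lG=o(d_\Sigma)$ near $\Sigma$, so $D^lG$ is differentiable with derivative zero at the points of $\Sigma$. Hence $G$ is of class $C^j$.

Finally, let $w$ and $w'$ be nearby points. If $|w-w'|\le d_\Sigma(w)/2$, then \eqref{eq:final} for $l=j+1$ yields
\[
\norm{D^jG(w)-D^jG(w')}\lesssim d_\Sigma(w)^{s-j-1}|w-w'|\lesssim|w-w'|^{s-j}.
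\]
Otherwise $d_\Sigma(w)$ and $d_\Sigma(w')$ are at most $3|w-w'|$, and the same bound follows from \eqref{eq:final} for $l=j$. Thus $G$ is of class $C^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Take the join of the simplicial double cover of a triangle by a hexagon with the identity map of the boundary of an $(n-1)$-simplex. Both joins are boundaries of convex polytopes in $\R^{n+1}$, and radial projection makes them smooth triangulations of $\bS^n$. We obtain a piecewise smooth map $\bS^n\to\bS^n$ of degree two whose branch set is an $(n-2)$-sphere. It is quasiregular by compactness, and Theorem \ref{thm:smoothing} applies.
\end{proof}

\part{Applications}\label{part:applications}

\section{Smooth branched covers of the sphere}

\begin{proof}[Proof of Corollary \ref{cor:Alexander}]
Fix smooth triangulations of the given manifold $M$ and of $\bS^n$. By Alexander's theorem \cite{Alexander}, there is an orientation preserving PL branched cover $M\to\bS^n$. After subdivision it is simplicial and non-degenerate, hence piecewise smooth. It is quasiregular by compactness, and the claim follows from Theorem \ref{thm:smoothing}.
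\end{proof}

\section{Snowflaked planes and Jacobians}

\begin{proof}[Proof of Theorem \ref{thm:planes}]
Let $k/n<\alpha<1$. The maps $F_{0,j}$ of Theorem \ref{thm:evolution} converge to a quasiconformal map $F$ of $\R^n$. By \eqref{eq:shell} and Lemma \ref{lemma:type}, $F$ has type $(|y|,|y|^\alpha)$ on $T\setminus\R^k$. The maps
\[
z\mapsto\rho^{-\alpha j}\bigl(F(\rho^jz)-F(\rho^je_n)\bigr)
\]
have the same distortion, and they have the same type on $T(\rho^{-j})\setminus\R^k$. A subsequence converges locally uniformly, and smoothly off $\R^k$, to a quasiconformal map $F_\infty$ of $\R^n$ with $J_{F_\infty}\simeq|y|^{-n(1-\alpha)}$. Apply \eqref{eq:qs} to the ball with center $a+2|a-b|e_n$ and radius $|a-b|$. This gives
\[
|F_\infty(a)-F_\infty(b)|\simeq|a-b|^\alpha\quad\text{for } a,b\in\R^k .
\]
We have proved the existence statements in (1) and (2); for $t=0$ we use the identity.

The converse statements are known, and we include the short arguments. In (2), local integrability of the Jacobian forces $t<n-k$. If $t<0$, then by \eqref{eq:qs} the map would be H\"older continuous on $\R^k$ with exponent $1-t/n>1$, hence constant there.

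In (1), the image $S$ of a bilipschitz embedding is closed and has positive $(k/\alpha)$-dimensional Hausdorff measure. So $n\ge k/\alpha$. If $n=k/\alpha$, then $S$ has a point of Lebesgue density. Rescaling the inverse of the embedding at this point and passing to a limit, we obtain a map $u\colon\R^n\to\R^k$ with $|u(w)-u(w')|\simeq|w-w'|^{1/\alpha}$. This is impossible, since $1/\alpha>1$.
\end{proof}

\section{Dimension distortion of parallel planes}

For the last application, we let the evolution run in many parallel tubes at once.

\begin{proof}[Proof of Theorem \ref{thm:parallel}]
Let $k/n<\alpha_0<1$. Take $\rho\le1/2$ and $\cH$ from Proposition \ref{prop:step} for the exponent $\alpha_0$, and let $\Theta=\rho^{\alpha_0-1}$. Let $Q\ge2$ be an integer and $\kappa=\rho/Q$.

The only tube of generation $0$ is $T$. A tube of generation $j$ is a translate of $T(\kappa^j)$. We divide it into $Q^m$ translates of $T(\kappa^j/Q)$, which we call its \emph{parts}. The translates of $T(\kappa^{j+1})$ concentric with the parts are the tubes of generation $j+1$. The intersection of all generations is $\R^k\times Y$, where $Y$ is a self-similar Cantor set of dimension
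\[
\beta'=\frac{m\log Q}{\log(1/\kappa)} .
\]

We construct diffeomorphisms $F_j$ of $\R^n$ with the following property. On each tube of generation $j$, the matrix field $\Theta^{-2j}(DF_j)^{\mathsf T}DF_j$ becomes a $4$-controlled metric when the tube is identified with $T$ by a translation and a scaling. Let $F_0=\id$, and suppose $F_j$ is given. The property then also holds on each part. In each part we take the rescaled deformation given by Proposition \ref{prop:step}. These maps act in disjoint sets, and we let $F_{j+1}$ be $F_j$ precomposed with all of them.

As in the proof of Theorem \ref{thm:evolution}(2), the maps $F_j$ are uniformly quasiconformal. Their limit $F$ satisfies $J_F\simeq\Theta^{nj}$ at almost all points which lie in generation $j$ but not in generation $j+1$. Such points contain a ball of radius comparable to $\kappa^j$ within distance $C\kappa^j$ of any given point of $\R^k\times Y$. Define $\alpha$ by $\kappa^{\alpha-1}=\Theta$, that is,
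\[
1-\alpha=(1-\alpha_0)(1-\beta'/m).
\]
By \eqref{eq:qs}, $|F(a)-F(b)|\simeq|a-b|^\alpha$ for $a,b\in\R^k\times Y$ with $|a-b|\le1$. Hence
\[
\dim_HF(\R^k\times\{y\})=k/\alpha\quad\text{for every } y\in Y .
\]

It remains to choose the parameters. Note that $\beta<m$, and take $Q=\lfloor\rho^{-\beta/(m-\beta)}\rfloor+1$. Then $\beta'>\beta$, and $\beta'\to\beta$ as $\rho\to0$. If $\alpha_0$ is close to $k/n$ and $\rho$ is small, then $\alpha$ is close to $(k+\beta)/n$. By assumption $(k+\beta)/n<k/\gamma$, so we can arrange that $k/\alpha>\gamma$.
\end{proof}

\end{document}
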